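\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Non-monotone random potentials without symmetry]{Non-monotone
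random potentials without symmetry:\\ Spectral tails and localisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two random Schr\"odinger operators on $\RR^d$ that are not
monotone in their random parameters: the alloy-type model with a
single-site potential of arbitrary sign and, for $d\ge2$, the random
displacement model. The parameters have a bounded density of compact
support. We assume neither a symmetry nor a small coupling. We prove that
the integrated density of states vanishes faster than any power at the
bottom of the spectrum, and that Anderson localisation holds there. The
only models left out are those displacement models whose single-site
potential does not scatter the constant function; they have van Hove
asymptotics. For alloy-type models our bound is attained, so that
Lifshits tails of the classical form can fail.
\end{abstract}

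\maketitle

\section{Introduction}

Near the bottom of its spectrum, a random Schr\"odinger operator should
have very few states, and these should be localised. For alloy-type
potentials with a single-site potential of fixed sign this is well
understood, see \cite{Sto01,BoKe05}, and \cite{SWZ26} for recent work on
irregular graphs. In that case the lowest energy belongs to a constant
configuration of coupling constants. A low eigenvalue forces a large
region to resemble this configuration, and the small probability of such
regions produces a Lifshits tail.

The argument breaks down if the operator is not monotone in the random
parameters, because the optimal configurations are then unknown. The two
standard examples are the alloy-type model with a sign-changing
single-site potential and the random displacement model. For the first,
Wegner estimates go back to \cite{Klo95,HiKl02}, and localisation is known
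in one dimension \cite{Stz00} and at weak disorder \cite{Klo02}. For the
second, it is known in a semiclassical regime \cite{Klo93} and, with a
generic periodic background, for small displacements \cite{GhKl10}.
Without a small parameter, progress in dimensions $d\ge2$ has relied on
reflection symmetry in all coordinate hyperplanes. This allows one to find
a periodic optimal configuration by Neumann bracketing
\cite{BLS08,KlNa09}, and it led to Lifshits tails \cite{KlNa09,KlNa10} and
to the localisation theorem of Klopp, Loss, Nakamura and Stolz
\cite{KLNS12}. The latter requires a symmetric single-site potential and
displacements whose range lies in a cube and includes its corners. It does
not cover, for instance, a radial potential displaced uniformly in a ball.

Does localisation at the bottom of the spectrum depend on these
symmetries? To our knowledge, this has remained open for both models.
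Theorem~\ref{main} shows that it does not. Our tail argument resembles that of M\"uller
and Richard \cite{MuRi07}, who proved Lifshits tails for percolation on
graphs without symmetries. Their upper bound needs no description of the
optimal configurations. A deterministic inequality, in their case
Cheeger's, shows that a small eigenvalue requires a large atypical region,
and such regions are exponentially rare. We use their device of
sorting the overlapping occurrences of a pattern into boundedly many
non-overlapping families. The proof for non-monotone
potentials takes three steps.

\emph{(i) \; Show that a low eigenvalue requires a large region without
improvable patterns.} Call a pattern improvable if the energy of every
positive solution can be lowered by a local change near it. No
configuration has spectrum below the almost-sure spectrum, so a low-lying
ground state has little weight near such patterns. Together with Harnack's
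inequality this gives Theorem~\ref{thm:rare}, our substitute for Cheeger's
inequality. The reasoning is akin to the treatment of minimal
configurations in Aubry--Mather theory.

\emph{(ii) \; Find one improvable pattern.} For the alloy-type model this
follows from concavity in the coupling constants, a property which is also
central in \cite{KlNa09}. For the displacement model it is the content of
Theorem~\ref{thm:rigid}. If there were no such pattern, the forces on all
scatterers would vanish. We continue this identity analytically to
arrangements far outside the random ensemble, and end up with a two-body
problem in empty space.

\emph{(iii) \; Prove a Wegner estimate without monotonicity.} Here we
adapt to the continuum the method of Bourgain \cite{Bou09}, see also
\cite{Kru12}, which combines Cartan's estimate with an induction on
scales. The result is Theorem~\ref{thm:wegner}.

Section~\ref{sec:models} defines the models, and
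Section~\ref{sec:patterns} contains steps (i) and (ii). The main result is
stated and proved in Section~\ref{sec:main}. The proof of
Theorem~\ref{thm:rigid} is postponed to Section~\ref{sec:rigid}, and step
(iii) to Section~\ref{sec:wegner}.

\section{Random operators and positive solutions}\label{sec:models}

Put $\Lambda_L:=\;]-L/2,L/2[^d$. The \emph{cell} of $j\in\ZZ^d$ is
$j+\Lambda_1$, and $\chi_j$ is its indicator function. For odd $L$, an
\emph{$L$-cube} is an integer translate of $\Lambda_L$. All potentials are
real. The letters $c,C$ denote positive constants which may change from
line to line.

\begin{definition}\label{def:models}
Let $\mu$ be a probability measure on $\RR^m$ with a bounded density and
compact support $A$. Let $\omega=(\omega_j)_{j\in\ZZ^d}$ have independent
components with law $\mu$. We consider $H_\omega=-\Delta+V_\omega$ on
$L^2(\RR^d)$ in two cases.
\begin{enumerate}
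\item In the \emph{alloy-type model}, $d,m\ge1$ and
\[ V_\omega(x)=W(x)+\sum_j\omega_j\cdot u(x-j). \]
Here $W$ is bounded and $\ZZ^d$-periodic, and $u\in
L^\infty(\RR^d;\RR^m)$ is non-zero with compact support. The usual case
is $m=1$. We put $\widehat A:=\conv A$.
\item In the \emph{displacement model}, $d=m\ge2$ and
\[ V_\omega(x)=\sum_jq(x-j-\omega_j). \]
Here $q\in L^\infty(\RR^d)$ and $\supp q+A\subset\Lambda_1$. We put
$\widehat A:=A$. After translating $q$ we may assume $0\in A$.
\end{enumerate}
We call $q$ \emph{transparent} if $(-\Delta+q)\psi=0$ has a positive
solution which equals $1$ outside a compact set.
\end{definition}

Let $E_0$ be the minimum of the almost-sure spectrum. We write
$H_{\omega,\Lambda}$ for the Dirichlet restriction to $\Lambda$, and
$\lambda_L$ for the lowest eigenvalue of $H_{\omega,\Lambda_L}$. The
\emph{integrated density of states} is
\begin{equation}\label{ids}
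N(E):=\lim_{L\to\infty}L^{-d}\,\mathbb E\,
\#\{\text{eigenvalues of }H_{\omega,\Lambda_L}\text{ in }]-\infty,E]\}.
\end{equation}
By Dirichlet bracketing, the limit equals the supremum over odd $L$.

A \emph{solution} always means a real solution on all of $\RR^d$, with no
condition at infinity. Expressions $\la\varphi,H\varphi\ra$ are understood
as quadratic forms. We collect some standard facts.

\begin{lemma}\label{lem:basic}
Let $H=-\Delta+V$, where $\|V\|_\infty$ and $|E|$ are bounded by a fixed
constant.
\begin{enumerate}
\item Non-negative solutions of $H\psi=E\psi$ satisfy
$\psi(x)\le\e^{C_0(1+|x-y|)}\psi(y)$. Those with $\psi(0)=1$, for all such
$V$ and $E$, form a precompact subset of $C^1_{\mathrm{loc}}$.
\item If $\psi$ is a positive solution, then
$\la\varphi,(H-E)\varphi\ra=\int\psi^2|\nabla(\varphi/\psi)|^2$ for
compactly supported $\varphi\in H^1$. In particular $H\ge E$.
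\item If the negative part $\psi_-$ of a solution lies in $L^2$, then
$\psi_-\in H^1$ and $\la\psi_-,(H-E)\psi_-\ra=0$.
\item If $V$ is periodic, then $\inf\spec H$ is the lowest eigenvalue on
the period torus. It is simple and has a positive eigenfunction.
\item $H_\omega\ge E_0$ for \emph{every} $\omega\in\widehat A^{\ZZ^d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Harnack's inequality together with elliptic regularity, (ii)
is an integration by parts, and (iv) is Floquet theory. For (iii), test
the equation with $\theta^2\psi_-$ to get
$\la\theta\psi_-,(H-E)\theta\psi_-\ra=\|\psi_-\nabla\theta\|^2$, and let
the cut-off function $\theta$ tend to $1$. For (v), fix $\varphi\in
C_c^\infty$. Then $\la\varphi,(H_\omega-E_0)\varphi\ra$ is a continuous
function of finitely many $\omega_j$ and is almost surely non-negative. In
the alloy-type model it is also affine.
\end{proof}

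\section{Improvable patterns}\label{sec:patterns}

The following notion measures by how much the pattern of $\omega$ near the
origin can be improved.

\begin{definition}\label{def:gain}
A measurable function $\gamma:A^{\ZZ^d}\to[0,1]$ is a \emph{gain} if there
are $R\in\mathbb N$ and $\eps_0>0$ with the following properties.
\begin{enumerate}
\item $\gamma$ depends only on the $\omega_j$ with $j\in\Lambda_R$.
\item Let $\omega\in A^{\ZZ^d}$, let $E\in[E_0,E_0+\eps_0]$, and let
$\psi$ be a positive solution of $H_\omega\psi=E\psi$. Then there are
$\omega'\in\widehat A^{\ZZ^d}$ and $\psi'\in H^1_{\mathrm{loc}}$ with
$|\psi'|\le2\psi$, such that $\omega'-\omega$, $V_{\omega'}-V_\omega$ and
$\psi'-\psi$ are supported in $\Lambda_R$ and
\[
\int_{\Lambda_R}\bigl(|\nabla\psi'|^2+(V_{\omega'}-E)\psi'^2\bigr)\le
\int_{\Lambda_R}\bigl(|\nabla\psi|^2+(V_\omega-E)\psi^2\bigr)
-\gamma(\omega)\psi(0)^2 .
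\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:rare}
Let $\gamma$ be a gain. Then, for all sufficiently small $\eps>0$ and all
$L\ge|\ln\eps|$,
\[
\PP(\lambda_L\le E_0+\eps)\le CL^d\;
\PP(\gamma\le\sqrt\eps\,)^{\,c|\ln\eps|^d}.
\]\end{theorem}

\begin{proof}
Choose an integer $L'\in[L,L+C]$ and a cube of $L'^d$ sites that contains
all sites on which $H_{\omega,\Lambda_L}$ depends. Replace $\omega$ by the
periodic extension of its restriction to this cube, and work on the torus
of side $L'$. If $\lambda_L\le E_0+\eps$, then the lowest eigenvalue $E$
on the torus lies in $[E_0,E_0+\eps]$. Let $\psi>0$ be its eigenfunction,
and let $\gamma_j$ be the gain of $\omega$ translated by $-j$.

Each cube $j+\Lambda_R$ meets fewer than $(2R)^d$ others. By greedy
colouring, the sites of the torus split into at most $(2R)^d$ classes such
that the cubes within a class are disjoint. Fix a class $J$ and make the
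changes of Definition~\ref{def:gain} at all $j\in J$ simultaneously. The
resulting pair $(\omega',\psi')$ is periodic, so parts (iv) and (v) of
Lemma~\ref{lem:basic} give
\[
0\le\la\psi',(H_{\omega'}-E_0)\psi'\ra
\le4\eps\|\psi\|^2-\sum_{j\in J}\gamma_j\psi(j)^2 .
\]
Sum over the classes and use Harnack's inequality twice. With $x,j$
ranging over the sites of the torus, we obtain
\[
\sum_x\psi(x)^2\sum_j\gamma_j\,\e^{-(2C_0+1)|j-x|}
\le C\sum_j\gamma_j\psi(j)^2\le C\eps\sum_x\psi(x)^2 .
\]
Hence there is a site $x$ with $\gamma_j\le C\eps\,\e^{(2C_0+1)|j-x|}$ for
all $j$. In particular, $\gamma_j\le\sqrt\eps$ whenever $|j-x|\le
c|\ln\eps|$. For fixed $x$, this ball contains at least $c|\ln\eps|^d$
sites whose cubes are disjoint, and the corresponding $\gamma_j$ are
independent copies of $\gamma$. A union bound over $x$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:alloy}
The alloy-type model has a gain with $\PP(\gamma\le t)\le C\sqrt t$ for
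all $t>0$.
\end{lemma}

\begin{proof}
We may assume $u_1\ne0$ and $\psi(0)=1$. Take $R$ with $\supp
u\subset\Lambda_R$. By Harnack's inequality, $c\le\psi\le C$ on
$\Lambda_R$. Fix $\varphi\in C_c^\infty(\Lambda_R)$ so close to
$\operatorname{sign}u_1$ in $L^1$ that $\int u_1\psi\varphi\ge c$ for all
such $\psi$.

Let $\delta:=\min\{1,\dist(\omega_0,\partial\widehat A)\}$, let
$\sigma=\pm1$, and let $\tau>0$ be a small constant. Add $\sigma\delta$ to
the first component of $\omega_0$, and put
$\psi':=\psi-\sigma\delta\tau\varphi$. Since $\psi$ is a solution, the
energy changes by
\[
\delta^2\tau^2\la\varphi,(H_\omega-E)\varphi\ra
+\sigma\delta\int u_1(\psi-\sigma\delta\tau\varphi)^2 .
\]
The average of this quantity over $\sigma$ is at most
$\delta^2(C\tau^2-2c\tau)$. For small $\tau$, one of the two signs
therefore shows that $\gamma=c\delta^2$ is a gain. Finally, the
$s$-neighbourhood of the boundary of the convex body $\widehat A$ has
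$\mu$-measure at most $Cs$.
\end{proof}

We turn to the displacement model, with $q\neq0$. Let $Q$ be the smallest
closed axis-parallel box containing $\supp q$. Then $Q+\conv
A\subset\Lambda_1$. Let $A^\circ\subset A$ be the set of Lebesgue density
points of $A$. It has the same, positive, measure as $A$.

\begin{definition}
An \emph{arrangement} is a set $X\subset\RR^d$ such that the boxes $x+Q$,
$x\in X$, are disjoint. Put $H_X:=-\Delta+\sum_{x\in X}q(\cdot-x)$. The
\emph{force} of a function $\psi\in C^1$ at $x$ is
\[
F_x(\psi):=\int q(y-x)\,\psi(y)\nabla\psi(y)\,\mathrm dy
=\frac12\,\nabla_x\int q(y-x)\,\psi(y)^2\,\mathrm dy .
\]
We call $X$ \emph{balanced} if $H_X\psi=E_0\psi$ has a positive solution
with $F_x(\psi)=0$ for all $x\in X$.
\end{definition}

Note that $H_\omega=H_{X_\omega}$ with
$X_\omega:=\{j+\omega_j:j\in\ZZ^d\}$.

\begin{theorem}\label{thm:rigid}
If $X_\omega$ is balanced for every $\omega\in(A^\circ)^{\ZZ^d}$, then $q$
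is transparent.
\end{theorem}

The proof is given in Section~\ref{sec:rigid}.

\begin{cor}\label{cor:disp}
If $q$ is not transparent, then the displacement model has a gain with
$\PP(\gamma\le t)\le1-c$ for all sufficiently small $t$.
\end{cor}

\begin{proof}
Choose $\omega^*\in(A^\circ)^{\ZZ^d}$ such that $X_{\omega^*}$ is not
balanced. We claim that some $n\in\mathbb N$ has the following property.
If $|\omega_j-\omega_j^*|<1/n$ for all $|j|\le n$, if
$E\in[E_0,E_0+1/n]$, and if $\psi$ is a positive solution of
$H_\omega\psi=E\psi$ with $\psi(0)=1$, then there are $|j|\le n$ and $a\in
A$ with
\[
\int\bigl(q(y-j-a)-q(y-j-\omega_j)\bigr)\psi(y)^2\,\mathrm dy\le-1/n .
\]
Suppose not. Letting $n\to\infty$ and using Lemma~\ref{lem:basic}(i), we
find a positive solution of $H_{\omega^*}\psi=E_0\psi$ such that, for
every $j$, the point $\omega_j^*$ minimises $a\mapsto\int
q(y-j-a)\psi(y)^2\,\mathrm dy$ over $A$. This function is $C^1$ and
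$\omega_j^*$ is a density point of $A$, so its gradient vanishes there.
Then $X_{\omega^*}$ is balanced, a contradiction.

Let $\gamma$ be $1/n$ if $|\omega_j-\omega_j^*|<1/n$ for all $|j|\le n$,
and $0$ otherwise. This is a gain with $\psi'=\psi$, and it is non-zero
with positive probability.
\end{proof}

\section{Tails and localisation at the lower spectral edge}
\label{sec:main}

\begin{theorem}\label{main}
Let $H_\omega$ be as in Definition~\ref{def:models}.
\begin{enumerate}
\item For the alloy-type model and all sufficiently small $\eps>0$,
\[ N(E_0+\eps)\le\exp\{-c|\ln\eps|^{d+1}\}. \]
\item For the displacement model with non-transparent $q$ and all
sufficiently small $\eps>0$,
\[ N(E_0+\eps)\le\exp\{-c|\ln\eps|^{d}\}. \]
\item In both cases there is $\eps_1>0$ such that, almost surely, the
spectrum of $H_\omega$ in $[E_0,E_0+\eps_1]$ is pure point with
exponentially decaying eigenfunctions.
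\item If $q$ is transparent, then $E_0=0$ and $cE^{d/2}\le N(E)\le
CE^{d/2}$ for all $E\ge0$.
\end{enumerate}
\end{theorem}

\begin{remarks}
(i) Lemma~\ref{lem:lower} shows that the bound in part (i) is optimal up
to the constant $c$. The Lifshits exponent $\lim_{\eps\downarrow0}\ln|\ln
N(E_0+\eps)|/|\ln\eps|$ is zero in that example.

(ii) Transparent potentials are those of the form $\Delta\psi/\psi$, with
$\psi>0$ equal to $1$ outside a compact set. This exceptional class
already appears in \cite{BLS08}. A non-zero $q$ of fixed sign is never
transparent, because $\int q\psi=\int\Delta\psi=0$. We make no claim about
the spectral type in the transparent case.

(iii) Under their symmetry assumptions, \cite{KlNa09,KlNa10,KLNS12} obtain
thinner tails and admit certain singular laws $\mu$. We do not know
whether the bound in part (ii) is optimal for some displacement model, and
we do not treat overlapping displaced potentials.
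\end{remarks}

\begin{lemma}\label{lem:upper}
For $\eps\in\;]0,1]$ and $\ell:=\lceil\eps^{-1/2}\rceil$ we have
$N(E_0+\eps)\le C\,\PP(\lambda_{2\ell}\le E_0+C\eps)$.
\end{lemma}

\begin{proof}
Take functions $\theta_z$, $z\in\ell\ZZ^d$, supported in
$z+\Lambda_{2\ell}$, with $\sum\theta_z^2=1$ and
$\sum|\nabla\theta_z|^2\le C\eps$. The map
$\varphi\mapsto(\theta_z\varphi)_z$ is isometric, and
\[
\sum_z\la\theta_z\varphi,H_\omega\theta_z\varphi\ra\le
\la\varphi,H_\omega\varphi\ra+C\eps\|\varphi\|^2 .
\]
By the min-max principle, the number of eigenvalues of
$H_{\omega,\Lambda_L}$ up to $E_0+\eps$ is at most the total number of
Dirichlet eigenvalues up to $E_0+C\eps$ of those cubes $z+\Lambda_{2\ell}$
that meet $\Lambda_L$. Each cube contributes at most $C\ell^d$
eigenvalues. Take expectations and let $L\to\infty$.
\end{proof}

The next example is modelled on the one-dimensional displacement model of
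\cite{BLS09}, where a ground state changes by a fixed factor across each
cell.

\begin{lemma}\label{lem:lower}
Let $m=d\ge1$, let $\mu$ be uniform on $[-1,1]^d$, and put
\[
W(x)=\pi^2\sum_{i=1}^d\cos^2(\pi x_i),\qquad
u_i(x)=-\pi^2\sin(\pi x_i)\,\chi_0(x).
\]
Then $E_0=0$ and $N(\eps)\ge\exp\{-C|\ln\eps|^{d+1}\}$ for small $\eps>0$.
\end{lemma}

\begin{proof}
For $\sigma\in\{\pm1\}^d$, the function $\exp(\sum_i\sigma_i\sin\pi x_i)$
is a positive Neumann eigenfunction of $-\Delta+W+\sigma\cdot u$ on
$\Lambda_1$ with eigenvalue $0$. Convexity and Neumann bracketing give
$H_\omega\ge0$ for all $\omega$.

Let the $i$-th component of $\omega_j^*$ be $+1$ if $j_i\le0$ and $-1$
otherwise. Multiples of the above eigenfunctions then fit together to a
solution $\Psi(x)=\prod_i\Psi_1(x_i)$ of $H_{\omega^*}\Psi=0$. The factor
$\Psi_1$ grows by $\e^2$ per cell up to the point $1/2$ and decreases by
$\e^2$ per cell afterwards. Take an odd $L$ with $L=3|\ln\eps|+O(1)$ and
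cut $\Psi$ off inside $\Lambda_L$. This test function shows that
$\lambda_L\le\eps$ whenever $|\omega_j-\omega_j^*|\le c\eps$ for all
$j\in\Lambda_L$. By \eqref{ids}, $N(\eps)\ge L^{-d}(c\eps)^{dL^d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts (i) and (ii) follow from Lemma~\ref{lem:upper} and
Theorem~\ref{thm:rare}, with the gains of Lemma~\ref{lem:alloy} and
Corollary~\ref{cor:disp}. In part (ii), the polynomial prefactor is
absorbed because $d\ge2$. The same results show that, for all
$\delta,s>0$,
\begin{equation}\label{initial}
\PP(\lambda_L\le E_0+L^{-\delta})\le L^{-s}
\quad\text{for all sufficiently large }L.
\end{equation}

For (iii) we quote the multi-scale analysis of \cite{DrKl89} and
\cite[Ch.~3]{Sto01}, combined with the Combes--Thomas estimate. It applies
to ergodic, uniformly bounded potentials which are independent in regions
more than a fixed distance apart. It yields the assertion of (iii) from
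\eqref{initial} and the following weak Wegner estimate: there is an open
interval $I\ni E_0$ such that, for every $s>0$ and all large odd $L$,
\[
\sup_{E\in I}\;\PP\bigl(\dist(E,\spec H_{\omega,\Lambda_L})
<\e^{-L^{1/4}}\bigr)\le L^{-s}.
\]
Theorem~\ref{thm:wegner} derives this estimate from \eqref{initial}.

In case (iv), the solution in Definition~\ref{def:models} is harmonic
outside $Q$, hence equal to $1$ there. Its translates fit together to a
solution of $H_\omega\psi_\omega=0$ with $c\le\psi_\omega\le C$. By
Lemma~\ref{lem:basic}(ii) and the min-max principle, each Dirichlet
eigenvalue of $H_\omega$ lies between two fixed multiples of the
corresponding eigenvalue of $-\Delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

The theorem follows from Lemmas~\ref{lem:finite}, \ref{lem:negative} and
\ref{lem:zero}. A balanced arrangement comes with a solution that may
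depend on the arrangement in an uncontrolled way. Our first task is to
remove this freedom.

Let $X_0$ be an arrangement, possibly empty, which is invariant under
$p\ZZ^d$ and satisfies $\inf\spec H_{X_0}>E_0$. Put
$G_0:=(H_{X_0}-E_0)^{-1}$. We use two results on periodic operators in
dimension $d\ge2$ \cite{Agm84,MuTs03}. First, there are a compact set
$\Gamma\subset\RR^d$ and a continuous family $(h_k)_{k\in\Gamma}$ of
positive solutions of $H_{X_0}h=E_0h$, with
\[
h_k(0)=1,\qquad h_k(x+z)=\e^{k\cdot z}h_k(x)\quad(z\in p\ZZ^d),
\]
such that every positive solution has the form $\int h_k\,\mathrm d\nu(k)$
for a finite measure $\nu$ on $\Gamma$. Second, for $|x-y|\ge1$,
\[
0\le G_0(x,y)\le C|x-y|^{-(d-1)/2}
\exp\bigl\{-\max_{k\in\Gamma}k\cdot(y-x)\bigr\}.
\]
Consequently, every positive solution $h$ satisfies
\begin{equation}\label{wake}
G_0(x,y)\,h(y)\le C|x-y|^{-(d-1)/2}\,h(x),\qquad|x-y|\ge1 .
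\end{equation}

A \emph{modification} of $X_0$ is an arrangement $X$ that differs from
$X_0$ in finitely many points. Put $v_X:=H_X-H_{X_0}$, and call $X$
\emph{regular} if $\inf\spec H_X>E_0$. In that case $1+G_0v_X$ is
invertible on $L^2$ of any box containing $\supp v_X$, and
\[
\psi_{X,k}:=(1+G_0v_X)^{-1}h_k=h_k-(H_X-E_0)^{-1}v_Xh_k
\]
solves $H_X\psi=E_0\psi$. This solution is non-zero because $h_k\notin
L^2$, and it is positive by parts (iii) and (i) of Lemma~\ref{lem:basic}.

\begin{lemma}\label{lem:common}
Let $\cF$ be a family of regular modifications of $X_0$. Suppose that one
obtains a balanced arrangement whenever finitely many modifications from
$\cF$, with repetitions allowed, are carried out at sufficiently distant
points of $p\ZZ^d$. Then there is one $k\in\Gamma$ such that
$F_x(\psi_{X,k})=0$ for all $X\in\cF$ and all $x\in X$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is compact, it suffices to treat finitely many
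$X^1,\dots,X^n\in\cF$ and the points $x$ whose boxes lie in a large open
cube $\Lambda$. We take $\Lambda$ to contain the supports of the
$v_{X^s}$.

For $M\in\mathbb N$ choose a large $R=R(M)\in p\mathbb N$ such that
$M^dR^{-(d-1)/2}\to0$ as $M\to\infty$. At each $z\in R\{1,\dots,M\}^d$
carry out the modification $X^s$ with $s\equiv z_1/R\pmod n$. Call $s$ the
type of $z$, and let $v_z$ be the corresponding translated potential. Let
$\psi$ be a positive solution without forces for the resulting
arrangement. Then
\[ h:=\psi+\sum_zG_0v_z\psi \]
solves $H_{X_0}h=E_0h$, and $h\ge0$ by Lemma~\ref{lem:basic}(iii). On
$z+\Lambda$ we have
\begin{equation}\label{multiple}
(1+G_0v_z)\psi=h-\sum_{z'\ne z}G_0v_{z'}\psi .
\end{equation}
Let $\tilde h$ be any positive solution for $X_0$, and put
$b:=\max_z\|\psi\|_{L^2(z+\Lambda)}/\tilde h(z)$. By \eqref{wake} and
Harnack's inequality, the sum in \eqref{multiple} has norm $o(1)\,b\,
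\tilde h(z)$ on $z+\Lambda$, uniformly in $z$ and $\tilde h$, as
$M\to\infty$. If $h=0$, this forces $b=0$, which is absurd. Hence $h>0$.
Taking $\tilde h=h$, we find $b\le C$ and
\begin{equation}\label{incoming}
\|(1+G_0v_z)\psi-h\|_{L^2(z+\Lambda)}=o(1)\,h(z)\quad\text{uniformly in }z.
\end{equation}

Normalise $h(0)=1$ and write $h=\int h_{k'}\,\mathrm d\nu_M(k')$. The
functions
\[
U_M(\xi):=\frac1{RM}\ln\int\e^{RMk'\cdot\xi}\,\mathrm d\nu_M(k')
\]
are convex and uniformly Lipschitz, and they vanish at $0$. Along a
subsequence they converge locally uniformly to a convex function $U$. Let
$\xi_0\in\;]0,1[^d$ be a point where $U$ is differentiable, and put
$k:=\nabla U(\xi_0)$.

Given $s$, choose points $z=z(M)$ of type $s$ with
$\xi_M:=z/(RM)\to\xi_0$. Let $\nu_{M,z}$ be the probability measure
proportional to $\e^{k'\cdot z}\mathrm d\nu_M(k')$. For a unit vector
$\eta$ and $\delta,t>0$, Markov's inequality gives
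\[
\nu_{M,z}\{(k'-k)\cdot\eta\ge\delta\}\le
\exp\bigl\{RM\,[U_M(\xi_M+t\eta)-U_M(\xi_M)-tk\cdot\eta-t\delta]\bigr\}.
\]
For small $t$ the square bracket has a negative limit. So $\nu_{M,z}$
converges to the Dirac measure at $k$. It follows that $k\in\Gamma$ and
$h(z+\cdot)/h(z)\to h_k$. By \eqref{incoming}, $\psi(z+\cdot)/h(z)$
converges to $\psi_{X^s,k}$ in $L^2(\Lambda)$, and hence in
$C^1_{\mathrm{loc}}(\Lambda)$. The forces pass to the limit, and $k$ does
not depend on $s$.
\end{proof}

\begin{lemma}\label{lem:finite}
Under the hypothesis of Theorem~\ref{thm:rigid}, every finite arrangement
$Y$ is balanced. In particular, the choice $Y=\varnothing$ shows
$E_0\le0$.
\end{lemma}

\begin{proof}
\emph{Step 1: making room.} Let $\omega\in A^{\ZZ^d}$ and let $t$ be
large. We move finitely many points of $X_\omega$ continuously, keeping
the boxes disjoint, until the potential agrees with that of $Y$ on
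$\Lambda_t$.

Choose $\delta>0$ with $Q+A\subset[-\frac12+\delta,\frac12-\delta]^d$. Let
$\theta:\ZZ^d\to[0,1]$ have finite support, be equal to $1$ for
$|j|_\infty\le10t$, and have Lipschitz constant at most $\delta/t$ with
respect to $|\cdot|_\infty$. Put $\sigma_i(j):=1$ if $j_i\ge0$ and
$\sigma_i(j):=-1$ otherwise. Displace the point $j+\omega_j$ by
$s\theta(j)\sigma(j)$, where $s$ increases from $0$ to $t$. If
$j_i-j_i'=|j-j'|_\infty=n\ge1$, then the two boxes are initially separated
by at least $2\delta n$ in the $i$-th coordinate, and this gap shrinks by
at most $\delta n$. So the boxes stay disjoint.

At the end, the slab $\{|x_1|<t-1,\ |x|_\infty<9t\}$ is empty. Now take
the points with labels $(0,i,0,\dots,0)$, $1\le i\le|Y|$, one at a time.
Slide each to the plane $x_1=t/2$, move it within this plane until it is
aligned with a point of $Y$, and slide it there. If $Y$ is filled in the
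order of increasing first coordinate, no collision occurs.

\emph{Step 2: analytic coordinates.} Suppose that finitely many points
$x_j$ of an arrangement vary near positions $x_j^0$. Let $\theta_j\in
C_c^\infty$ be $1$ on the $j$-th box and $0$ on all other boxes. The
diffeomorphism
\[ \Phi(y):=y+\sum_j(x_j-x_j^0)\,\theta_j(y) \]
pulls the potential back to the fixed potential of the arrangement $x^0$,
as in \cite{Hun86}. In the new variables, the energy and the $L^2$-norm
are quadratic forms whose coefficients are analytic in $(x_j)$. The same
construction works on a torus.

\emph{Step 3: the case where $\inf\spec H_\omega=E_0$ for all periodic
$\omega\in(A^\circ)^{\ZZ^d}$.} Let $\cC$ be the connected component of the
space of labelled arrangements on the torus of side $L$ that contains
$\prod_j(j+\conv A)$. By Step~2, the lowest eigenvalue is a real-analytic
function on $\cC$. It equals $E_0$ on $\prod_j(j+A^\circ)$, a set of
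positive measure, and hence on all of $\cC$. Using the ground state of one
arrangement as a test function for the nearby ones, we see that its forces
vanish. For large $L$, the motion of Step~1 takes place in $\cC$. We
obtain a positive solution at energy $E_0$, without forces at $Y$, for a
potential which agrees with that of $Y$ on $\Lambda_t$. Letting
$t\to\infty$ and using Lemma~\ref{lem:basic}(i), we conclude that $Y$ is
balanced.

\emph{Step 4: the remaining case.} Now $\inf\spec H_\omega>E_0$ for some
periodic $\omega\in(A^\circ)^{\ZZ^d}$. Apply Lemma~\ref{lem:common} to
$X_0=X_\omega$ and the family of all regular modifications $X_{\omega'}$
with $\omega'\in(A^\circ)^{\ZZ^d}$. Let $k$ be the resulting vector, and
put $h:=h_k$.

Let $B$ be the finite set of labels moved in Step~1. Let
$\cC\subset(\RR^d)^B$ be the open connected set of positions that these
points can reach while all others stay fixed. Let $\cR$ be the connected
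component of the open set of regular positions that contains the initial
one. For $X\in\cR$ define
\begin{equation}\label{energy}
\begin{split}
e(X)&:=\min_{w\in H^1}\Bigl\{\la w,(H_{X_0}-E_0)w\ra+\int
v_X(h+w)^2\Bigr\}\\
&=\la h,v_Xh\ra-\la v_Xh,(H_X-E_0)^{-1}v_Xh\ra .
\end{split}
\end{equation}
The minimum is attained at $h+w=\psi_{X,k}$. The expression in braces is
the energy of $\psi=h+w$ for $H_X-E_0$ minus that of $h$ for
$H_{X_0}-E_0$. Substitute $\psi\circ\Phi=h+w'$ with $\Phi$ from Step~2. It
becomes a coercive quadratic functional of $w'$ with analytic
coefficients. So $e$ is real-analytic on $\cR$. Keeping the minimiser
fixed while $X$ varies shows that $\nabla_{x_j}e=2F_{x_j}(\psi_{X,k})$.

This gradient vanishes on $\cR\cap\prod_{j\in B}(j+A^\circ)$, which has
positive measure because each $\omega_j$ is a density point. Hence $e$ is
constant on $\cR$, and the forces at the movable points vanish throughout
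$\cR$.

We claim that $\cR=\cC$. Otherwise there are $X_n\in\cR$ converging to a
non-regular $X\in\cC$. The operators converge in the norm resolvent sense,
and their essential spectrum is that of $H_{X_0}$. So $E_0$ is the lowest
eigenvalue of $H_X$. It is isolated and simple, with an eigenfunction
$\varphi>0$, and the lowest eigenpairs $(E_n,\varphi_n)$ of $H_{X_n}$
converge to $(E_0,\varphi)$. Since $e(X_n)$ is constant, \eqref{energy}
shows that $\la v_{X_n}h,\varphi_n\ra^2/(E_n-E_0)$ is bounded. Hence $\la
v_Xh,\varphi\ra=0$, and there is $w\in L^2$ with $(H_X-E_0)w=-v_Xh$.

For every $s\in\RR$, the function $h+w-s\varphi$ is then a solution whose
negative part lies in $L^2$. By Lemma~\ref{lem:basic}(iii), this negative
part is a multiple of $\varphi$. It cannot be positive everywhere, because
$h\notin L^2$. So $h+w\ge s\varphi$ for all $s$, which is absurd.

Thus the final arrangement of Step~1 lies in $\cR$. We let $t\to\infty$ as
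in Step~3.
\end{proof}

It remains to study two scatterers at $0$ and $y=r\eta$, where $|\eta|=1$
and $r\to\infty$. From now on $G_0$ is convolution with the standard
fundamental solution $G_0(x)$ of $-\Delta-E_0$, and $K$ is the operator on
$L^2(Q)$ with kernel $G_0(x-x'-y)$. For a solution $\psi$ put
$\rho_0:=q\psi$ and $\rho_1:=q\,\psi(y+\cdot)$. Since $\nabla G_0$ is odd,
$\la\rho_0,\nabla G_0\rho_0\ra=0$. Therefore
\begin{equation}\label{force}
F_0(\psi)=\la\rho_0,\nabla(\psi+G_0\rho_0)\ra .
\end{equation}
When $1+G_0q$ is invertible on $L^2(Q)$, we put $T:=q(1+G_0q)^{-1}$. This
operator is symmetric, and $\rho_0=T(\psi+G_0\rho_0)$.

\begin{lemma}\label{lem:negative}
If every finite arrangement is balanced, then $E_0$ is not negative.
\end{lemma}

\begin{proof}
Suppose $E_0=-\kappa^2$ with $\kappa>0$, and take $X_0=\varnothing$. By
Lemma~\ref{lem:basic}(ii), $H_Y\ge E_0$ for every finite arrangement $Y$.

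We first show that $\{0\}$ is regular. Otherwise $E_0$ is an eigenvalue of
$H_{\{0\}}$, with an eigenfunction $\varphi>0$ that tends to $0$ at
infinity. Put $\varphi_y:=\varphi(\cdot-y)$. For large $r$ we have
$\varphi>\varphi_y$ on $Q$ and $\varphi_y>\varphi$ on $y+Q$. With
$\varphi^+:=\max\{\varphi,\varphi_y\}$ and
$\varphi^-:=\min\{\varphi,\varphi_y\}$, it follows that
\[
\la\varphi^+,(H_{\{0,y\}}-E_0)\varphi^+\ra
=-\|\nabla\varphi^-\|^2-\kappa^2\|\varphi^-\|^2<0,
\]
a contradiction. A partition of unity, as in Lemma~\ref{lem:upper}, shows
that $\{0,y\}$ is regular for large $r$, too.

Lemma~\ref{lem:common}, applied to all regular finite arrangements, gives
$h(x)=\e^{k\cdot x}$ with $|k|=\kappa$. Put
\[
\rho:=Th,\qquad f(\eta):=\int\rho(x)\,\e^{\kappa\eta\cdot x}\,\mathrm dx .
\]
For the arrangement $\{0\}$, formula \eqref{force} yields
$\la\rho,h\ra=0$. For $\{0,y\}$ we have, with $\beta:=\e^{k\cdot y}$,
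\[
\rho_0=T(h-K\rho_1),\qquad\rho_1=T(\beta h-K^*\rho_0).
\]
The number $g:=G_0(y)$ is of order $r^{-(d-1)/2}\e^{-\kappa r}$, so
$g\beta^{\pm1}\to0$. The kernel of $K$ equals
$g\,(\e^{\kappa\eta\cdot(x-x')}+o(1))$ in $C^1(Q\times Q)$. Hence
$\rho_1/\beta\to\rho$ and
\[
w:=-K\rho_1=-g\beta\bigl(f(-\eta)\,\e^{\kappa\eta\cdot x}+o(1)\bigr)
\quad\text{in }C^1(Q).
\]
By \eqref{force} and the symmetry of $T$,
\[
0=\la\rho+Tw,kh+\nabla w\ra
=-g\beta\bigl((k+\kappa\eta)f(\eta)f(-\eta)+o(1)\bigr).
\]
So $f(\eta)f(-\eta)=0$ for all $\eta$. As $f$ is real-analytic on the
connected unit sphere, $f=0$.

Every solution of $(-\Delta+\kappa^2)\phi=0$ in a ball is a locally
uniform limit of superpositions of the functions $\e^{\kappa\eta\cdot x}$,
by expansion in spherical harmonics. Thus $G_0\rho$ vanishes near
infinity, and by analyticity outside $Q$. The positive solution
$\psi_{\{0\},k}$ therefore equals $h$ outside $Q$. For every $\omega$,
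multiples of its translates fit together to a solution of
$H_\omega\psi_\omega=E_0\psi_\omega$ with $ch\le\psi_\omega\le Ch$. Apply
Lemma~\ref{lem:basic}(ii) first to $H_\omega$ and then to $-\Delta$. This
gives
\[
\la\phi,(H_\omega-E_0)\phi\ra\ge c\int h^2|\nabla(\phi/\psi_\omega)|^2
\ge c\kappa^2\int h^2(\phi/\psi_\omega)^2\ge c\|\phi\|^2
\]
for all $\phi\in C_c^\infty$, contradicting the definition of $E_0$.
\end{proof}

\begin{lemma}\label{lem:zero}
If $E_0=0$ and every finite arrangement is balanced, then $q$ is
transparent.
\end{lemma}

\begin{proof}
Let $\psi$ be a positive solution without forces for $\{0,y\}$. The
function $\psi+G_0\rho_0+G_0\rho_1(\cdot-y)$ is harmonic on $\RR^d$ and
bounded below by $-C\ln(2+|x|)$. So it is a constant $\alpha$, and
\eqref{force} reads
\begin{equation}\label{twobody}
\la\rho_0,\nabla K\rho_1\ra=0 .
\end{equation}
Multiply \eqref{twobody} by $r^{d-1}/(\psi(0)\psi(y))$ and let
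$r\to\infty$ along a subsequence. We obtain two positive solutions of
$(-\Delta+q)\phi=0$ for which the product of the integrals $\int q\phi$
vanishes. Hence there is one, $\psi_*$, such that $\rho:=q\psi_*$ has
integral zero. As before, $\psi_*+G_0\rho$ is constant. The constant is
the mean of $\psi_*$ over large spheres, so we may normalise it to $1$.

The operator $1+G_0q$ is invertible. Indeed, if $\phi=-G_0q\phi$, then
\[
\int q\phi=\la q\phi,\psi_*+G_0\rho\ra=\la\phi+G_0q\phi,\rho\ra=0 .
\]
So $\phi\to0$ at infinity, and the maximum principle for $\phi/\psi_*$
gives $\phi=0$. Thus $T$ is defined, and $T1=\rho$.

We must show that $G_0\rho$ vanishes near infinity. Let $P_l$ be the
harmonic part of the homogeneous polynomial
$\xi\mapsto\int\rho(x)(-x\cdot\xi)^l\,\mathrm dx/l!$. Taylor expansion
gives $G_0\rho=\sum_lP_l(\partial)G_0$ near infinity, and
$\la\rho,\phi\ra=\sum_l(-1)^lP_l(\partial)\phi(0)$ for $\phi$ harmonic in
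a large ball. Suppose that $P:=P_n$ is the first non-zero $P_l$. Then
$n\ge1$. Put $\delta:=r^{1-d-n}$, so that $\nabla G_0\rho=O(\delta)$ at
distance $r+O(1)$ from the origin.

Write $\alpha-K\rho_1=\alpha_0+w_0$ and $\alpha-K^*\rho_0=\alpha_1+w_1$,
with constants $\alpha_i$ and $w_i(0)=0$. Then
$\rho_i=\alpha_i\rho+Tw_i$, and in $C^1(Q)$
\[
\|w_0\|\le C\bigl(\delta|\alpha_1|+r^{1-d}\|w_1\|\bigr),\qquad
\|w_1\|\le C\bigl(\delta|\alpha_0|+r^{1-d}\|w_0\|\bigr).
\]
So the $\alpha_i$ do not both vanish. Normalise $\max_i|\alpha_i|=1$. Then
$\|w_i\|=O(\delta)$ and $\alpha_i-\alpha=O(r^{2-d-n}+\delta\ln r)$, whence
$\alpha_0\alpha_1\to1$. Inserting $\rho_i=\alpha_i\rho+Tw_i$ into
\eqref{twobody} gives $\la\rho,\nabla K\rho\ra=O(\delta^2)$. On the other
hand,
\[
\la\rho,\nabla K\rho\ra
=(-1)^n\bigl(\nabla P(\partial)^2G_0\bigr)(-y)+O(r^{-d-2n}).
\]
The leading term is homogeneous of degree $1-d-2n$, while
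$\delta^2=o(r^{1-d-2n})$ because $d\ge2$. So the leading term vanishes for
all $\eta$, and $P(\partial)^2G_0$ is a distribution supported at the
origin. Applying $\Delta$ to it shows that $|\xi|^2$ divides $P(\xi)^2$.
Since $|\xi|^2$ is irreducible over $\RR$ for $d\ge2$, it divides $P$.
This is impossible for a non-zero harmonic polynomial.
\end{proof}

\section{Wegner estimates}\label{sec:wegner}

Throughout this section $|E-E_0|\le1$, constants are uniform in $E$, and
$G_\Lambda:=(H_{\omega,\Lambda}-E)^{-1}$ for an $L$-cube $\Lambda$. Its
norm is infinite if $E$ is an eigenvalue. Distances are measured in the
maximum norm. We first record that the randomness enters analytically.

\begin{lemma}\label{lem:analytic}
After a change of variables which preserves every cell, the form of
$H_\omega-E$ is
\[
\int\bigl(g_\omega\nabla\varphi\cdot\nabla\bar\varphi+U_\omega|\varphi|^2\bigr).
\]
The coefficients at $x$ depend only on the $\omega_j$ with $|j-x|\le R_0$,
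for some fixed $R_0$. They extend holomorphically to all $\omega_j$ in a
fixed complex neighbourhood $\mathcal N$ of $\conv A$. There they are
uniformly bounded, and $\operatorname{Re}g_\omega\ge c$.
\end{lemma}

\begin{proof}
For the alloy-type model no change of variables is needed. For the
displacement model write $Q=\prod_iQ_i$. Since $0\in A$ and $Q+\conv
A\subset\Lambda_1$, there are $\theta_i\in C_c^\infty(]-\frac12,\frac12[)$
equal to $1$ on $Q_i$, with $1+a_i\theta_i'>0$ for all $a\in\conv A$. Take
$\Theta_i\in C_c^\infty(]-\frac12,\frac12[)$ with values in $[0,1]$ and
equal to $1$ near $\supp\theta_i$. Put $\Theta(x):=\prod_i\Theta_i(x_i)$
and
\[ \Phi_a(x)_i:=x_i+a_i\,\Theta(x)\,\theta_i(x_i). \]
Because $\theta_i\,\partial_i\Theta=0$, the Jacobian determinant is
$\prod_i(1+a_i\Theta\theta_i')>0$. So $\Phi_a$ is a proper local
diffeomorphism of $\RR^d$, and hence a diffeomorphism. It is the identity
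outside $\Lambda_1$ and the translation by $a$ on $Q$. Using
$\Phi_{\omega_j}$ in the cell of $j$ makes the potential independent of
$\omega$ and the remaining coefficients rational in $\omega_j$.
\end{proof}

\begin{lemma}\label{lem:cartan}
Let $S\subset\ZZ^d$ be finite and non-empty, and fix $\omega$ outside $S$.
Suppose that $\|G_\Lambda\|\le\e^M$, with $M\ge1$, for one choice $a^0\in
A^S$ of the remaining variables. Then, for all $t>0$,
\[
\mu^{\otimes S}\{\|G_\Lambda\|>\e^t\}\le
C^{|S|}\exp\Bigl\{-\frac{c\,t}{|S|M^{d+1}}\Bigr\},
\]
with constants that do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
For $a\in\mathcal N^S$, let $B(a):H^1_0(\Lambda)\to H^{-1}(\Lambda)$ be
the operator given by the form in Lemma~\ref{lem:analytic}. For real $a$,
the norm of $B(a)^{-1}$ on $L^2$ is comparable to $\|G_\Lambda\|$. Fix $s$
such that $B(a)+s$ is uniformly coercive, and put
\[
G^0:=B(a^0)^{-1},\qquad Z(a):=(B(a)+s)^{-1}\bigl(B(a^0)-B(a)\bigr)G^0 .
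\]
Then
\begin{equation}\label{parametrix}
B(a)\bigl(G^0+Z(a)\bigr)=1-sZ(a).
\end{equation}
Let $S_i$ be the union of the cells of $\Lambda$ whose centres are within
distance $R_0+1+i$ of $S$. For $\phi:=G^0f$ we have $\|Z(a)f\|\le
C\|\phi\|_{H^1(S_0)}\le C\e^M\|f\|$.

We show that $Z(a)$ is small on a subspace of small codimension, by an
iteration taken from \cite{BeHa03}. Let $n:=\lceil M\rceil+1$, and
subdivide $S_n$ into cubes of a small side $\delta$. Consider those $f$
for which $\phi$ has mean zero on each of these cubes. For $i\le n$, the
inequalities of Poincar\'e and Caccioppoli give, in $L^2$-norms,
\[
\|\phi\|_{S_i}\le\delta\|\nabla\phi\|_{S_i},\qquad
\|\nabla\phi\|_{S_i}^2\le C\|\phi\|_{S_{i+1}}
\bigl(\|\phi\|_{S_{i+1}}+\|f\|\bigr).
\]
Iterating $n$ times, we find $\|\phi\|_{S_1}\le C\delta\|f\|$, and then
$\|\phi\|_{H^1(S_0)}\le C\sqrt\delta\,\|f\|$. We fix $\delta$ small
enough. Then there is an orthogonal projection $\Pi$ of rank at most
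$C|S|M^d$, independent of $a$, such that $\|sZ(a)(1-\Pi)\|\le1/2$.

Put $Y(a):=(1-sZ(a)(1-\Pi))^{-1}sZ(a)$. Then
\[ 1-sZ=\bigl(1-sZ(1-\Pi)\bigr)(1-Y\Pi). \]
The determinant $D(a)$ of $1-\Pi Y(a)\Pi$ on the range of $\Pi$ is
holomorphic, and $D(a^0)=1$. With $M_1:=C|S|M^{d+1}$, Cramer's rule and
\eqref{parametrix} give $|D|\le\e^{M_1}$ and, for real $a$,
\[ \|G_\Lambda\|\le\e^{M_1}/|D(a)| . \]

For $\zeta\in(\conv A)^S$, the function $\tau\mapsto
D(a^0+\tau(\zeta-a^0))$ is holomorphic in a fixed neighbourhood of
$[0,1]$. It is bounded there by $\e^{M_1}$ and equals $1$ at $0$. By
Cartan's estimate \cite[Lecture~11]{Lev96}, its modulus is smaller than
$\e^{M_1-t}$ only on a subset of $[0,1]$ of length at most
$C\e^{-ct/M_1}$. Integrate in polar coordinates around $a^0$ in the convex
body $(\conv A)^S$, which costs a factor $m|S|$. Finally, the density of
$\mu^{\otimes S}$ with respect to normalised Lebesgue measure on this body
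is at most $C^{|S|}$.
\end{proof}

\begin{theorem}\label{thm:wegner}
Assume \eqref{initial}, and put $b:=12d+16$. Then there is an open
interval $I\ni E_0$ such that, for all $E\in I$ and all sufficiently large
odd $L$,
\[
\PP\bigl(\|G_{\Lambda_L}\|>\e^{L^{1/4}}\bigr)\le2\exp\{-L^{1/b^2}\}.
\]
\end{theorem}

\begin{proof}
Call an $\ell$-cube $\Lambda'$ \emph{good} if
$\|G_{\Lambda'}\|\le\e^\ell$ and
$\|\chi_xG_{\Lambda'}\chi_y\|\le\ell^{-2d}$ whenever $|x-y|\ge\ell/4$.
Otherwise call it \emph{bad}. Put $s:=2db^2+2$, and consider the statement
\begin{equation}\label{hyp}
\PP(\Lambda_\ell\text{ is bad})\le p:=\ell^{-s}.
\end{equation}
By \eqref{initial} and the Combes--Thomas estimate, \eqref{hyp} holds for
every sufficiently large odd $\ell=\ell_0$ and all $E\in
I:=\;]E_0-1,E_0+\ell_0^{-1/4}[$. We show that \eqref{hyp} for a large
$\ell$ implies, for all odd $L\in[\ell^b,\ell^{b^2}]$,
\begin{equation}\label{step}
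\PP\bigl(\Lambda_L\text{ is bad or }\|G_{\Lambda_L}\|>\e^{L^{1/4}}\bigr)
\le2\e^{-\ell}.
\end{equation}
The right-hand side is at most $2\exp\{-L^{1/b^2}\}\le L^{-s}$. So
induction along the scales $\ell_0^{b^n}$ proves the theorem.

\emph{Step 1: good cubes.} Let $(H_{\omega,\Lambda_L}-E)\phi=f$. For a
site $x\in\Lambda_L$, choose an $\ell$-cube $\Lambda'\subset\Lambda_L$
that contains all sites of $\Lambda_L$ within distance $\ell/2$ of $x$.
Cut $\phi$ off at distance $\ell/3$ from $x$. The commutator of the
cut-off function with $\Delta$ is supported on $O(\ell^{d-1})$ cells and
is controlled by Caccioppoli's inequality. If $\Lambda'$ is good, applying
$G_{\Lambda'}$ gives
\begin{equation}\label{gri}
\|\chi_x\phi\|\le2\e^\ell\|f\|_{L^2(\Lambda')}
+\frac12\max_{|y-x|\le\ell}\|\chi_y\phi\| .
\end{equation}
In particular, if all $\ell$-cubes in $\Lambda_L$ are good, then
$\|G_{\Lambda_L}\|\le4L^{d/2}\e^\ell\le\e^{2\ell}$.

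\emph{Step 2: resampling.} Partition $\ZZ^d$ into cubic blocks of side
$\ell$. To each $\ell$-cube assign the blocks that contain a site within
distance $R_0$ of it. There are at most $3^d$ of them, and they determine
whether the cube is good. Call the cube \emph{suspect} if, for some
subcollection of its blocks, the conditional probability of being bad
given the variables in that subcollection exceeds $\sqrt p$. Bad cubes are
suspect. By Markov's inequality, a cube is suspect with probability at
most $C\sqrt p$.

The probability that $\Lambda_L$ contains $\ell$ suspect cubes with
pairwise disjoint sets of blocks is at most $(CL^d\sqrt
p)^\ell\le\e^{-\ell}$. Exclude this event. Then the union $S$ of the
blocks of all suspect cubes consists of at most $7^d\ell$ blocks.

Now resample the variables in $S$. Cubes with no block in $S$ remain good.
Each of the at most $C\ell^{d+1}$ other cubes becomes bad with probability
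at most $\sqrt p$. Indeed, either all its blocks are resampled, or it was
not suspect. Hence, with positive probability, all $\ell$-cubes in
$\Lambda_L$ are good after resampling.

There are at most $L^{C\ell}$ possible sets $S$. For each fixed $S$, the
property just established depends only on the variables outside $S$. By
Step~1, it implies the hypothesis of Lemma~\ref{lem:cartan} with
$M=2\ell$. If $S$ is empty, Step~1 bounds $G_{\Lambda_L}$ directly. Since
$L^{1/4}\ge\ell^{3d+4}$, the probability that
$\|G_{\Lambda_L}\|>\e^{L^{1/4}}$ outside the excluded event is at most
\[
L^{C\ell}\,C^{\ell^{d+1}}\exp\{-cL^{1/4}\ell^{-2d-2}\}\le\e^{-\ell}.
\]

\emph{Step 3: decay.} Suppose that $\|G_{\Lambda_L}\|\le\e^{L^{1/4}}$ and
that $S$ has at most $7^d\ell$ blocks. Let $|x-y|\ge L/4$ and
$\phi:=G_{\Lambda_L}\chi_yf$ with $\|f\|=1$. There is a cubic shell around
$x$, with radii between $L/16$ and $L/8$ and width at least $cL/\ell$,
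which does not meet $S$. Starting from any cell near the middle of this
shell, we can iterate \eqref{gri} at least $cL/\ell^2\ge\sqrt L$ times,
without a source term. So $\phi$ has norm at most $2^{-\sqrt
L}\e^{L^{1/4}}$ on these cells. Cut $\phi$ off in the middle of the shell
and apply $G_{\Lambda_L}$ to the commutator. This gives
\[
\|\chi_x\phi\|\le CL^d\,2^{-\sqrt L}\,\e^{2L^{1/4}}\le L^{-2d}.
\]
Thus $\Lambda_L$ is good, and \eqref{step} follows.
\end{proof}

\end{document}
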